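# The topological four-genus of two-bridge knots and torus knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the average topological four-genus of two-bridge knots with $c$ crossings is asymptotic to $\kappa\sqrt c$ for a constant $\kappa>0$. The best previous upper bound was $O(c/\log c)$. The proof combines the Koseleff–Pecker coding of continued fractions by a free monoid with a new splitting theorem for Hermitian forms. The splitting theorem also determines the topological four-genus of every torus knot, and the $\mathbb Z$-slice genus of every knot up to an additive error of $4$.

## 1. Introduction

Let $g_{\rm top}(K)$ be the least genus of a locally flat oriented surface in $B^4$ bounded by the knot $K$. Let $g_{\mathbb Z}(K)$ be the least genus of such a surface whose complement has fundamental group $\mathbb Z$, and let $g_3(K)$ be the Seifert genus.

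For a Seifert matrix $V$ and $\omega\in S^1\setminus\{1\}$, let $\sigma_\omega$ and $\eta_\omega$ be the signature and nullity of $(1-\omega)V+(1-\bar\omega)V^T$. Put $\hat\sigma=\max\{|\sigma_\omega|:\Delta_K(\omega)\ne0\}$. Then
$$\tfrac12\hat\sigma\le g_{\rm top}\le g_{\mathbb Z}\le g_3; \tag{1}$$
see [Po] for the first inequality.

### Two-bridge knots

Let $\bar g(c)$ be the average of $g_{\rm top}$ over two-bridge knots of crossing number $c$, counted up to mirror image. Baader, Kjuchukova, Lewark, Misev and Ray [BKLMR] proved sublinear growth of the average four-genus in a related model. The best previous bounds are due to Cohen, Lowrance, Madras and Raanes [CLMR]:
$$\sqrt{c/2\pi}-o(1)\le \bar g(c)\le 9.75\,c/\log c. \tag{2}$$

**Theorem A.** *Every two-bridge knot satisfies $\frac12\hat\sigma\le g_{\rm top}\le\max\{\frac12\hat\sigma+1,\,4\}$. Moreover, the limit*
$$\kappa=\lim_{c\to\infty}\bar g(c)/\sqrt c$$
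*exists, and $1/\sqrt{2\pi}\le\kappa<\infty$.*

### Torus knots

The smooth four-genus of $T(p,q)$ is $g_3=(p-1)(q-1)/2$, by Kronheimer and Mrowka. The asymptotic ratio $g_{\rm top}/g_3$ was known to be at least $1/2$. It was bounded above successively by $3/4$ [BFLL], $2/3$ [Mc] and $14/27$ [BBL].

Baader, Banfield and Lewark [BBL] proved $g_{\rm top}=\hat\sigma/2$ for three strands, and equality to within $1$ for four and six strands. They suggested that equality might hold for all torus knots. We prove that it does.

**Theorem B.** *Let $p,q\ge2$ be coprime, and let $N(\theta)$ be the number of pairs of positive integers $(i,j)$ with $i/p+j/q<\theta$. Then $T(p,q)$ satisfies*
$$g_{\rm top}=g_{\mathbb Z}=\frac{\hat\sigma}2=\frac{(p-1)(q-1)}2-\min_{\substack{0<\theta<1\\ pq\theta\notin\mathbb Z}}\bigl(N(\theta)+N(1-\theta)\bigr).$$
*In particular, $g_{\rm top}(T(p,q))=pq/4+O(p+q)$.*

### Arbitrary knots

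Let $\mathcal A$ be the Alexander module of $K$ over $\Lambda=\mathbb Z[t^{\pm1}]$. Put
$$\mu=\max_{\omega\ne1}\bigl(|\sigma_\omega|+\eta_\omega\bigr),\qquad r=\max_{\mathfrak m}\dim_{\Lambda/\mathfrak m}\mathcal A/\mathfrak m\mathcal A,$$
where $\mathfrak m$ runs over the maximal ideals of $\Lambda$. The integer $\mu$ is even, and $r$ is at most the number of generators of $\mathcal A$.

**Theorem C.** *Every knot satisfies*
$$\max\{\mu,\ r\}\le 2g_{\mathbb Z}\le\max\{\mu,\ r+8\}.$$

The lower bound follows from [BF, FL]. The upper bound is new. Unlike the known bound $2g_{\mathbb Z}\le\deg\Delta_K$ (see [FL]), it does not involve the degree of the Alexander polynomial. The equality $g_{\rm top}=\hat\sigma/2$ of Theorem B fails for general knots, even for positive three-braid knots [Ya].

We make no new claim about the smooth four-genus, and we do not evaluate $\kappa$.

### Method

Koseleff and Pecker [KP] encode continued fractions $[\pm1,\dots,\pm1]$ as words in a free monoid on two matrices $P,M$. Word length is crossing number, and exchanging the two letters in the interior of a word gives the mirror image. In Section 5 we use this to treat the whole signature function of a random two-bridge knot as a symmetric random walk, whose supremum has order $\sqrt c$. Viewing signatures as quasimorphisms goes back to [GG], and cutting into blocks appears in [BKLMR].

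Theorem C converts the signature estimate into a genus estimate. Its proof, in Sections 2–4, shortens a presentation matrix of the Blanchfield pairing and is independent of [KP]. Section 2 follows the plan of the classical proof of the Hasse–Minkowski theorem, with a polynomial approximation in the spirit of [Sa, Su]. Section 3 adapts the Eichler–Kneser approximation method, after inverting $1-t$ as Trotter did.

## 2. A local–global principle over $\mathbb Q(x)$

We use standard facts from [Lam]: the Hasse–Minkowski theorem, Springer's theorem on residue forms, Milnor's exact sequence for $W(k(x))$, and the fact that isotropic Pfister forms are hyperbolic. We also use weak approximation for the nonzero isotropic vectors of a nonsingular isotropic quadratic form of dimension at least $3$. This holds because those vectors form a smooth rational variety.

Let $k$ be a field of characteristic zero. In this section, a *form over $k(x)$* is a nondegenerate Hermitian form for the extension $k(\sqrt x)/k(x)$. It has a diagonalization $\varphi=\langle a_1,\dots,a_n\rangle$ with $a_i\in k(x)^\times$, and an associated quadratic form
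$$q_\varphi=\sum a_i(u_i^2-xv_i^2).$$
Over an extension of $k(x)$, we say that $\varphi$ is isotropic, or represents $c$, if $q_\varphi$ does. The following facts are immediate.

- The values of $\varphi$ are closed under multiplication by *norms* $u^2-xv^2$.
- An isotropic form represents everything.
- $\varphi\perp-\psi$ is isotropic exactly when $\varphi$ and $\psi$ have a common nonzero value.
- Over a field in which $x$ is a square, every nonzero form is isotropic.

A *point* is a closed point of $\mathbb P^1_k$. The phrase "at $P$" means over the completion of $k(x)$ at $P$.

**Theorem 2.1.** *Let $h$ be a form over $\mathbb Q(x)$ of dimension $n\ge3$. Suppose $h$ is isotropic over $\mathbb Q_v(x)$ for every place $v$ of $\mathbb Q$, and at every point of $\mathbb P^1_{\mathbb Q}$. Then $h$ is isotropic over $\mathbb Q(x)$.*

**Lemma 2.2.** *A form $\langle a_1,a_2,a_3\rangle$ is isotropic over $k(x)$ if it is isotropic at $x=0$ and at all finite zeros and poles of the $a_i$.*

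*Proof.* The quadratic form $\rho$ of $\langle a_1,a_2,a_3,a_1a_2a_3\rangle$ is similar to a Pfister form. It is therefore hyperbolic at the listed points. At all other finite points its coefficients are units. So all its second residues vanish, and by Milnor's sequence its Witt class comes from $W(k)$.

Since $W(k)\to W(k((x)))$ is injective, $\rho$ is hyperbolic. A six-dimensional subform of an eight-dimensional hyperbolic form is isotropic. ∎

**Lemma 2.3.** *Let $k=\mathbb Q_v$, and let $\varphi$ be a form over $k(x)$ of dimension at least $2$ representing $c\neq0$. Let $G\in k[x]$ satisfy $G(0)\ne0$, and suppose $\varphi$ is isotropic at every zero of $G$. Then $\varphi$ represents $cGg$ for every $g\in k[x]$ of degree $\deg G$ whose coefficients are sufficiently close to those of $G$.*

*Proof.* Write $\varphi=\langle c\rangle\perp\varphi'$. At each zero of $G$, the form $\varphi'$ represents $-c$. This is clear if $x$ is a square there. Otherwise $\varphi$ contains the hyperbolic plane $\langle c,-c\rangle$ there, and we cancel $\langle c\rangle$.

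Approximating the representing vectors, we find that $\varphi'$ represents $-cb$ over $k(x)$, where $b\in k(x)^\times$ takes the value $1$ at each zero of $G$. It suffices to show that $\langle1,-b,-Gg\rangle$ is isotropic. We check the points listed in Lemma 2.2.

If $g$ is close to $G$, the roots of $g$ are close to those of $G$. At a zero of $Gg$, the value of $b$ is then close to $1$, so $b$ is a square there. At $x=0$, and at the finitely many finite zeros and poles of $b$, the value of $Gg$ is close to the nonzero value of $G^2$. So $Gg$ is a square there. ∎

*Proof of Theorem 2.1.* We use induction on $n$. The case $n=3$ is Lemma 2.2.

For $n\ge4$, write $h=\varphi_1\perp-\varphi_2$ with $\dim\varphi_1=2$ and all diagonal entries in $\mathbb Q[x]$. We shall find $c\in\mathbb Q(x)^\times$ such that both forms $\varphi_i\perp\langle-c\rangle$ satisfy the hypotheses of the theorem. Their dimensions are $3$ and $n-1$. By induction both $\varphi_i$ then represent $c$, so $h$ is isotropic.

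*Step 1: the bad points.* Let $\Pi$ be the product of the distinct monic irreducible polynomials that divide $x$ or some entry. Let $T$ consist of $\infty$ and the zeros of $\Pi$. At each $P\in T$, choose a common nonzero value $c_P$ of $\varphi_1$ and $\varphi_2$. Let $c_0$ be the product of the factors of $\Pi$ at which $c_P$ has odd valuation.

By the Chinese remainder theorem, there are $d\in\mathbb Q[x]$ prime to $\Pi$ with $\deg d<\deg\Pi$, a number $\lambda\in\mathbb Q^\times$, and a parity $\epsilon$, with the following property. The quotient $c_0g/c_P$ is a square at every $P\in T$ whenever the polynomial $g$ satisfies
$$g\equiv d\pmod\Pi,\qquad g\text{ has leading coefficient }\lambda,\qquad \deg g\equiv\epsilon\pmod2. \tag{3}$$

*Step 2: the bad places.* Choose a finite set $S$ of places of $\mathbb Q$, containing $2$ and $\infty$, such that for $p\notin S$:

1. $d$ and the monic factors of $\Pi$ are $p$-integral, and $d,\Pi$ are coprime modulo $p$;
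2. $\lambda$ and the leading coefficients of the entries are $p$-adic units;
3. if $\dim\varphi_2\ge3$, then $\varphi_2$ is isotropic over $\mathbb Q_p(x)$.

To see that condition 3 can be arranged, apply Lemma 2.2 to three entries of $\varphi_2$. At each finite $P\in T$, their six-dimensional quadratic form has a residue form of dimension at least $3$. This residue form is isotropic over almost all completions of the residue field.

Choose also a prime $\ell\notin S$ that splits completely in a number field containing square roots of $-1$, of the leading coefficients of the entries, and of all roots $\theta$ of $\Pi$. Over $\mathbb Q_\ell(x)$, the elements $-1$ and $\theta-x$ are norms, and hence so are all the entries. Both $\varphi_i$ are therefore isotropic over $\mathbb Q_\ell(x)$.

*Step 3: construction of $c$.* Let $v\in S$. Weak approximation for the isotropic vectors of $q_h$ over $\mathbb Q_v(x)$ gives a common value of $\varphi_1,\varphi_2$ that lies in the square class of $c_P$ at each point above each $P\in T$. After multiplying by a square, we can write this value as $c_0g_v$, with $g_v\in\mathbb Q_v[x]$ squarefree and prime to $\Pi$.

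Then $d/g_v$ is a square modulo $\Pi$, the leading coefficient of $g_v$ is $\lambda$ times a square, and $\deg g_v\equiv\epsilon$. Fix a large integer $m\equiv\epsilon\pmod 2$, the same for all $v\in S$. We can choose $r_v\in\mathbb Q_v[x]$, prime to $\Pi$ and of degree greater than $\deg\Pi$, such that
$$G_v=g_v\,(r_v^2-x\Pi^2)$$
has degree $m$ and satisfies (3). Indeed, this only prescribes the degree of $r_v$, its leading coefficient, and its residue modulo $\Pi$.

The second factor is a norm, so both $\varphi_i$ represent $c_0G_v$. Both are also isotropic at every zero of $G_v$:

- at a zero of the second factor, $x$ is a square;
- at a zero of $g_v$, the form $q_{\varphi_i}$ has unit coefficients and represents an element of odd valuation.

The polynomials of degree $m$ satisfying (3) are
$$d+\Pi\cdot(\lambda x^{m-\deg\Pi}+\text{arbitrary lower terms}).$$
By strong approximation, there is such a polynomial $g\in\mathbb Q[x]$ that is $p$-integral for $p\notin S\cup\{\ell\}$ and arbitrarily close to $G_v$ for all $v\in S$. Put $c=c_0g$.

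*Step 4: each $\varphi_i$ represents $c$ over every $\mathbb Q_v(x)$.* For $v\in S$, Lemma 2.3 shows that $\varphi_i$ represents $c_0G_v^2g$, and hence $c$. For $v=\ell$, the form $\varphi_i$ is isotropic.

For any other prime $p$, condition 3 lets us assume $\varphi_i=\langle a_1,a_2\rangle$. Apply Lemma 2.2 to $\langle a_1,a_2,-c\rangle$. It is isotropic at the points above $T$ by Step 1. If $\xi$ is a root of $g$, conditions 1 and 2 show that $\xi$, $a_1(\xi)$ and $a_2(\xi)$ are units of $\mathbb Q_p(\xi)$. The residue form of $q_{\varphi_i}$ at $\xi$ is thus a four-dimensional form with unit coefficients over a nondyadic local field. It is isotropic, as required.

*Step 5: each $\varphi_i\perp\langle-c\rangle$ is isotropic at every point $P$ of $\mathbb P^1_{\mathbb Q}$.* For $P\in T$ this is Step 1. Let $P\notin T$. By Step 4 and Springer's theorem, over each completion of the residue field of $P$, one of the two residue forms is isotropic.

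If $c$ has even valuation at $P$, there is only one nonzero residue form. If $c$ has odd valuation, the residue forms are the reductions of $q_{\varphi_i}$ and of a multiple of $u^2-xv^2$. Isotropy of the second then implies isotropy of the first.

In both cases the first residue form is isotropic over every completion. Hasse–Minkowski and Springer's theorem finish the proof. ∎

## 3. Splitting off a hyperbolic plane

Give $O=\Lambda[(1-t)^{-1}]$ the involution $\bar t=t^{-1}$. Put
$$z=(1-t)^{-1},\qquad w=z\bar z,\qquad R=\mathbb Z[w^{\pm1}].$$
Then $z+\bar z=1$ and $O=\mathbb Z[z,w^{-1}]=R\oplus Rz$. With
$$x=\Bigl(\frac{1+t}{1-t}\Bigr)^2=1-4w,$$
we have $\mathbb Q(t)=\mathbb Q(\sqrt x)$. Real values $x\le0$ correspond to $t\in S^1\setminus\{1\}$.

Hermitian forms $h$ are linear in the second variable. A *hyperbolic pair* $(e,f)$ satisfies $h(e,e)=h(f,f)=0$ and $h(e,f)=1$. Call $e$ *good* if $h(e,e)=0$ and $h(e,y)=1$ for some $y$. A good vector extends to a hyperbolic pair, with
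$$f=y-z\,h(y,y)\,e. \tag{4}$$

**Theorem 3.1.** *Let $A$ be a Hermitian $n\times n$ matrix over $O$ with $\det A\ne0$. Suppose that*

1. *$A$ has rank at least $9$ modulo every maximal ideal of $O$;*
2. *$A(\omega)$ has both a positive and a negative eigenvalue for every $\omega\in S^1\setminus\{1\}$.*

*Then $L=(O^n,A)$ contains a hyperbolic pair.*

We need two further published results.

- **(U)** For every prime $p$, each quadratic form of dimension at least $9$ over $\mathbb Q_p(x)$ is isotropic. This is due to Parimala and Suresh for odd $p$ [PS], and to Leep, using work of Heath-Brown, for all $p$ [Le].
- **(W)** A quadratic form of dimension at least $3$ over $\mathbb R(x)$ is isotropic if it is indefinite for all but finitely many real $x$ [Wi].

**Lemma 3.2.** *Let $N$ be a free Hermitian module of finite rank over an $O$-algebra with compatible involution. Suppose the algebra is complete with respect to an ideal $I=\bar I$. If $N/IN$ has a good vector, then so does $N$.*

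*Proof.* Lift $e$ and $y$, and rescale $y$ so that $h(e,y)=1$. Suppose $a=h(e,e)\in I^j$. Then $e'=e-zay$ satisfies $h(e',e')=wa^2h(y,y)\in I^{2j}$. Iterate and pass to the limit. ∎

The *nondegenerate part* of a form is its quotient by its radical.

**Lemma 3.3.** *Let $B$ be an $R$-algebra such that $B$ and $O_B=B\otimes_RO$ are principal ideal domains. Let $N$ be a free Hermitian $O_B$-module of finite rank, possibly degenerate. Consider two conditions.*

*(a) Modulo every maximal ideal $\mathfrak m$ of $O_B$, the Gram matrix has rank at least $2$. If $\mathfrak m=\bar{\mathfrak m}$, the nondegenerate part of this reduction is isotropic.*

*(b) The nondegenerate part of $N$ is isotropic over the fraction field.*

*If (a) holds, the $\pi$-adic completion of $N$ has a good vector for every prime $\pi$ of $B$. If both hold, $N$ has a good vector.*

*Proof.* Put $k=B/\pi$, so that $O_B/\pi=k[z]/(z^2-z+w)$. If this ring is local, (a) and Lemma 3.2 give a good vector in $N/\pi N$.

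Otherwise the ring is $k\times k$, with the involution exchanging the factors. The form is then a bilinear pairing of rank at least $2$ between two $k$-vector spaces. Choose $u_1,u_2$ in the first and $u_1',u_2'$ in the second with pairing matrix the identity. Then $(u_1,u_2')$ is good.

In both cases Lemma 3.2 gives a good vector $e_\pi$ in the completion.

Now assume (b) as well. The radical is a direct summand, so we may assume the Gram determinant $\delta\in B$ is nonzero. By weak approximation there is a nonzero isotropic vector $e$ over the fraction field with $e\equiv e_\pi\pmod\pi$ for all $\pi\mid\delta$. Rescale $e$ to be primitive in $N$.

The scalar is a unit at the primes dividing $\delta$, so $h(e,N)$ is the unit ideal at these primes. The same holds at all other primes, since there the form is unimodular and $e$ is primitive. Thus $e$ is good. ∎

*Proof of Theorem 3.1.* By hypothesis 1, the $9\times9$ minors of $A$ generate the unit ideal. So $A$ has rank at least $9$ over every field to which $O$ maps.

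*Step 1: a rational pair.* Apply Lemma 3.3 with $B=\mathbb Q[w^{\pm1}]$.

If $\mathfrak m=\bar{\mathfrak m}$, the reduction modulo $\mathfrak m$ gives a quadratic form of rank at least $9$ over the number field fixed by the involution. At a real place with $x>0$, it is indefinite because it is a sum of multiples of $u^2-xv^2$. At a real place with $x\le0$, it is indefinite by hypothesis 2. Hasse–Minkowski gives (a).

For (b) we use Theorem 2.1. Isotropy over each $\mathbb Q_v(x)$ follows from (U) and (W). Isotropy at all points other than $x=1,\infty$ follows from the first assertion of Lemma 3.3. At $x=1$, the element $x$ is a square.

At $\infty$, since $-x$ is a norm, the form is isometric to a diagonal form with entries in $\mathbb Q^\times$. These entries have both signs, by hypothesis 2 for $x\ll0$. Since $n\geq5$, the form is isotropic there by Hasse–Minkowski.

Thus $L[1/m]$ contains a hyperbolic pair $(e,f)$ for some integer $m\ge1$. In Steps 2 and 3 we fix a prime $p\mid m$ and write hats for $p$-adic completions.

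*Step 2: a $p$-adically integral pair.* Quadratic forms in at least five variables are isotropic over finite fields and over $\mathbb F_p(w)$. Lemma 3.3 with $B=\mathbb F_p[w^{\pm1}]$ therefore gives a good vector in $L/pL$. By Lemma 3.2, $\hat L$ contains a hyperbolic pair $(e_p,f_p)$.

*Step 3: joining the two pairs.* We first show that Lemma 3.3 applies to $B=\hat R[1/p]$, for which $O_B=\hat O[1/p]$.

Let $(D,\xi)$ be $(\hat R,w)$ or $(\hat O,z)$. Then $D$ is a Noetherian domain, and $D/p$ is a localization of $\mathbb F_p[\xi]$. For $a\in D\setminus pD$, write $D/(p,a)=\mathbb F_p[\xi]/(a_0)$, with $a_0$ monic of degree $j$.

By completeness, $D/(a)$ is spanned over $\mathbb Z_p$ by $1,\dots,\xi^{j-1}$. Hence $(a)$ contains a monic polynomial $a_1\in\mathbb Z_p[\xi]$ of degree $j$. Its reduction must be $a_0$. So $a_1/a$ is a unit modulo $p$, and hence a unit.

Every nonzero element of $D[1/p]$ is thus a polynomial over $\mathbb Q_p$ times a unit of $D$. It follows that $B$ and $O_B$ are principal ideal domains whose residue fields are finite over $\mathbb Q_p$.

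Moreover, each unit of $\hat R$ is congruent modulo $p^3$ to an element of $R$, and $1+p^3\hat R$ consists of squares. So every square class of $\operatorname{Frac}B$ meets $\mathbb Q_p(w)$. Consequently (U) holds over $\operatorname{Frac}B$ too.

Now let $N\subset\hat L[1/p]$ be the module of vectors orthogonal to both $e$ and $e_p$. It is a direct summand of corank at most $2$. Its Gram matrix therefore has rank at least $9-4=5$ over every residue field and over the fraction field.

Condition (a) holds because quadratic forms in at least five variables over $p$-adic fields are isotropic. Condition (b) holds by (U), since the associated quadratic form has rank at least $10$. Hence $N$ contains a hyperbolic pair $(u,u')$.

The vectors $e$ and $e_p$ lie in the orthogonal complement of this pair and are good there. Complete them there to hyperbolic pairs $(e,f')$ and $(e_p,f'')$. Any two consecutive terms of the sequence
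$$(v_{-1}^p,v_0^p,\dots,v_5^p)=(f,\ e,\ f'+u',\ u,\ f''+u',\ e_p,\ f_p)$$
form a hyperbolic pair.

*Step 4: approximation.* For a hyperbolic pair $(a,b)$ and any vector $y$, put
$$y'=y+(1-h(b,y))\,a,\qquad \Phi(a,b,y)=y'-z\,h(y',y')\,b.$$
By (4), $(b,\Phi(a,b,y))$ is a hyperbolic pair. If $(b,y)$ is already a hyperbolic pair, then $\Phi(a,b,y)=y$. The map $\Phi$ is $p$-adically continuous.

By the Chinese remainder theorem, $L[1/m]$ is dense in $\prod_{p\mid m}\hat L[1/p]$. Choose $y_1,\dots,y_5\in L[1/m]$ with $y_i$ close to $v_i^p$ for every $p\mid m$. Define
$$v_{-1}=f,\qquad v_0=e,\qquad v_i=\Phi(v_{i-2},v_{i-1},y_i).$$
Then $(v_4,v_5)$ is a hyperbolic pair in $L[1/m]$ that is close to $(e_p,f_p)$ for every $p\mid m$. If the approximations are close enough, it is integral at each such $p$. It therefore lies in $L$. ∎

## 4. Proofs of Theorems C and B

A Hermitian matrix $A$ over $\Lambda$ with $\det A\ne0$ *presents* the pairing $(a,b)\mapsto\bar a^TA^{-1}b\in\mathbb Q(t)/\Lambda$ on its cokernel. We use two results.

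- **Feller–Lewark** [FL, Theorem 1.1], building on Freedman's work. The number $2g_{\mathbb Z}(K)$ is the least size of a Hermitian matrix $A$ over $\Lambda$ that presents the Blanchfield pairing of $K$ and has $\operatorname{sign}A(1)=0$.
- **Borodzik–Friedl** [BF, Lemma 3.2]. Every Hermitian presentation $A$ of the Blanchfield pairing satisfies $\operatorname{sign}A(\omega)-\operatorname{sign}A(1)=\sigma_\omega$, up to a global sign convention.

*Proof of Theorem C.* Take $A$ of size $n=2g_{\mathbb Z}$ as in the first result. Its cokernel is $\mathcal A$. Hence $\det A(1)=\pm1$, the nullity of $A(\omega)$ is $\eta_\omega$, and $A$ has rank at least $n-r$ modulo every maximal ideal. Also $|\operatorname{sign}A(\omega)|=|\sigma_\omega|$. In particular $n\ge\max\{\mu,r\}$.

Suppose that $n>\max\{\mu,r+8\}$. Then Theorem 3.1 applies, and
$$O^n=(Oe\oplus Of)\perp L'$$
for a hyperbolic pair $(e,f)$. We construct a presentation of size $n-2$.

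Let $e^\perp$ be the orthogonal complement of $e$ in $\mathbb Q(t)^n$. Let $N_0$ be the image of $\Lambda^n\cap e^\perp$ in the Hermitian space $e^\perp/\mathbb Q(t)e$, and let $N=N_0^{**}$ be its reflexive hull. Since $\Lambda$ is regular of dimension two, $N$ is projective. It is therefore free [Sw], of rank $n-2$.

These constructions commute with localization. Since $N_0\otimes O\cong L'$ is projective, we have $N\otimes O\cong L'$.

Over the discrete valuation ring $D=\Lambda_{(t-1)}$, the matrix $A$ is unimodular, and a multiple $e_0$ of $e$ is a primitive isotropic vector. So $N\otimes D\cong(D^n\cap e^\perp)/De_0$ is unimodular.

As $\Lambda=O\cap D$, the Gram matrix $A'$ of $N$ has entries in $\Lambda$. Over $O$, the matrix $A$ is congruent to
$$A'\oplus\begin{pmatrix}0&1\\1&0\end{pmatrix}. \tag{5}$$
The ratio $\det A'/\det A$ is a unit of both $O$ and $D$, hence of $\Lambda$.

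The element $1-t$ is invertible modulo $\det A$. So passing from $\Lambda$ to $O$ changes neither cokernel, nor the module $(\det A)^{-1}\Lambda/\Lambda$ in which both pairings take their values. By (5), $A'$ presents the same pairing as $A$.

Also by (5), $A'(\omega)$ and $A(\omega)$ have equal signatures for $\omega\ne1$. Both matrices are nonsingular at $1$, so $\operatorname{sign}A'(1)=0$. This contradicts the minimality of $n$. ∎

**Corollary 4.1.** *If $\mathcal A$ is cyclic, then $g_{\mathbb Z}\le\max\{\frac12\hat\sigma+1,4\}$. If moreover the roots of $\Delta_K$ on $S^1$ are simple, then $g_{\mathbb Z}\le\max\{\frac12\hat\sigma,4\}$.*

*Proof.* Here $r\le1$, so Theorem C gives $g_{\mathbb Z}\le\max\{\mu/2,4\}$. At a root $\omega\in S^1$ of $\Delta_K$ we have $\eta_\omega=1$, and the signatures on either side of $\omega$ differ from $\sigma_\omega$ by $1$. Hence $\mu\le\hat\sigma+2$.

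At a simple root the determinant changes sign, so both values $\sigma_\omega\pm1$ occur nearby. If all roots on $S^1$ are simple, this gives $\mu=\hat\sigma$. ∎

Two-bridge knots and torus knots have cyclic Alexander modules. Together with (1), this proves the first assertion of Theorem A.

*Proof of Theorem B.* The Alexander polynomial of a torus knot has simple roots. By (1) and Corollary 4.1, it follows that $g_{\rm top}=g_{\mathbb Z}=\hat\sigma/2$ whenever $\hat\sigma/2\ge4$ or $\hat\sigma/2=g_3$. We show that one of these always holds.

Consider the $2g_3$ numbers $i/p+j/q$ with $0<i<p$ and $0<j<q$. They are symmetric about $1$, and none equals $1/2$ or $1$. In particular $N(1)=g_3$.

For $pq\theta\notin\mathbb Z$, Litherland's formula [Li] says that $\sigma_{e^{2\pi i\theta}}$ is, up to sign, the number of them inside $(\theta,\theta+1)$ minus the number outside. Thus
$$\tfrac12|\sigma_{e^{2\pi i\theta}}|=|g_3-N(\theta)-N(1-\theta)|. \tag{6}$$

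The four maps $(i,j)\mapsto(2i-a,2j-b)$, with $a,b\in\{0,1\}$, show that $4N(1/2)\le N(1)$. Taking $\theta$ near $1/2$ gives
$$\hat\sigma/2\ge g_3-2N(1/2)\ge g_3/2.$$
If $g_3\ge7$, then $\hat\sigma/2\ge4$. The remaining cases are covered by the following.

- For $T(2,q)$, $T(3,4)$ and $T(3,5)$, we have $N(1/2)=0$, so $\hat\sigma/2=g_3$.
- For $T(3,7)$ and $T(4,5)$, we have $g_3=6$ and $N(1/2)=1$, so $\hat\sigma/2\ge4$.

The expression inside the absolute value on the right of (6) is at least $-N(1/2)\ge-g_3/4$. So its largest absolute value is its maximum, which gives the stated formula. Finally, $N(\theta)=pq\theta^2/2+O(p+q)$ uniformly in $\theta$, which gives the asymptotic formula. ∎

## 5. The average over two-bridge knots

In this section $C$ denotes absolute constants.

### 5.1. The Koseleff–Pecker words

Let
$$P=\begin{pmatrix}1&1\\1&0\end{pmatrix},\qquad M=\begin{pmatrix}0&1\\1&1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
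acting as Möbius transformations. Conjugation by $J$ exchanges $P$ and $M$. We use the following results of [KP, §3].

- The map $W\mapsto W(\infty)=\alpha/\beta$ is a bijection from the words $W=PGP$ in the letters $P,M$ onto $\mathbb Q_{>1}$.
- The length $|W|$ is the crossing number of the two-bridge link $S(\alpha/\beta)$.
- If $\beta^2\equiv\pm1\pmod\alpha$, then the reverse of $G$ is either $G$ or $G$ with its letters exchanged.

Let $d(W)$ be the number of letters $P$ minus the number of letters $M$. Modulo $2$, the matrix $P$ has order three and $M=P^{-1}$. Thus $\alpha$ is odd and $\beta$ is even exactly when $3\mid d(W)$. Let $\mathcal W_c$ be the set of words $PGP$ of length $c$ with this property. It has $2^{c-2}/3+O(1)$ elements.

By Schubert's classification, a two-bridge knot up to mirror image corresponds to an odd $\alpha$ and a set $\{\pm\beta^{\pm1}\}$ modulo $\alpha$. This set has two even representatives in $(0,\alpha)$, or one if $\beta^2\equiv\pm1$. So every such knot with $c$ crossings comes from exactly two words of $\mathcal W_c$, apart from $O(2^{c/2})$ knots that come from one.

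Since $g_{\rm top}\le c$, the number $\bar g(c)$ differs by $o(1)$ from the average of $g_{\rm top}$ over $\mathcal W_c$.

### 5.2. A function-valued quasimorphism

Let $\Gamma\subset PGL_2(\mathbb Z)$ consist of the matrices of determinant $1$ that are congruent to $I$ modulo $2$. It has finite index, and it is free on
$$X=PM=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad Y=MP=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
A word $W$ lies in $\Gamma$ exactly when $6\mid d(W)$. Write $|\gamma|_\Gamma$ for word length in $X^{\pm1},Y^{\pm1}$.

Write $\gamma\in\Gamma$ as an alternating product of nonzero powers of $X$ and $Y$. For $\lambda\in(0,2]$, form the symmetric tridiagonal matrix with one row for each power. Its diagonal entry is $\lambda a$ for $X^a$ and $-\lambda a$ for $Y^a$, and the entries next to the diagonal are $1$. Let $f_\gamma(\lambda)$ be its signature, with $f_1=0$.

The determinant is a nonzero polynomial in $\lambda$ of degree at most $|\gamma|_\Gamma$. So $f_\gamma$ is a step function with at most $|\gamma|_\Gamma$ discontinuities. In the supremum norm,
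$$\|f_\gamma\|\le|\gamma|_\Gamma,\qquad f_{\gamma^{-1}}=f_{J\gamma J}=-f_\gamma,\qquad \|f_{\gamma\gamma'}-f_\gamma-f_{\gamma'}\|\le9. \tag{7}$$

The middle identities hold because the signs of the off-diagonal entries do not affect the signature.

For the last inequality, note that deleting a row and the corresponding column changes a signature by at most $1$. If the product $\gamma\gamma'$ has no cancellation, deleting at most three rows in total at the junction shows that the defect is at most $3$. In general, write $\gamma=uv$, $\gamma'=v^{-1}u'$ and $\gamma\gamma'=uu'$ without cancellation, and apply this bound three times.

Fix representatives of the cosets $\Gamma\backslash PGL_2(\mathbb Z)$, including $I$ and $\operatorname{diag}(1,-1)$. Write each word as $W=\gamma(W)\tau$, with $\gamma(W)\in\Gamma$ and $\tau$ a representative. Put $F_W=f_{\gamma(W)}$. Appending a letter multiplies $\gamma(W)$ on the right by an element of a fixed finite set. Hence
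$$\|F_{WW'}-F_W\|\le C|W'|. \tag{8}$$

For $W\in\mathcal W_c$, expand $W(\infty)$ as an even continued fraction:
$$W(\infty)=[2a_1,2b_1,\dots,2a_g,2b_g]=\gamma_0(\infty),\qquad\gamma_0=X^{a_1}Y^{b_1}\cdots X^{a_g}Y^{b_g}.$$
Up to mirror image, the knot has a bidiagonal Seifert matrix with diagonal $(a_1,-b_1,\dots,a_g,-b_g)$ and superdiagonal entries $1$ [BZ, Ch. 12]. Therefore $|\sigma_\omega|=|f_{\gamma_0}(|1-\omega|)|$.

The coset representative of $W$ is $I$ or $\operatorname{diag}(1,-1)$, so it fixes $\infty$. Thus $\gamma(W)=\gamma_0X^k$ for some $k$, and $\|F_W-f_{\gamma_0}\|\le1$. The first assertion of Theorem A now gives
$$g_{\rm top}\bigl(S(W(\infty))\bigr)=\tfrac12\|F_W\|+O(1). \tag{9}$$

### 5.3. Sums of random step functions

**Lemma 5.1.** *Let $Z$ be a random step function on $(0,2]$ with countably many possible values, having the same law as $-Z$. Let $b$ be its number of discontinuities. Suppose $\mathbb E\|Z\|^2\le a^2$ and $\mathbb E(b\|Z\|^2)\le\nu$, with $a,\nu$ finite and positive. Then independent copies $Z_i$ satisfy*
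$$\mathbb E\|Z_1+\dots+Z_m\|\le Ca\sqrt{m\log(2+\nu/a^2)}.$$
*Moreover, $m^{-1/2}\,\mathbb E\|Z_1+\dots+Z_m\|$ converges.*

*Proof.* Let $\mathcal N(\varepsilon)$ be the least number of pairs of random variables $U\le U'$, with $\|U'-U\|_{L^2}\le\varepsilon$, needed so that each $Z(\lambda)$ lies between the members of some pair. The bracketing maximal inequality [VW, Theorem 2.14.2] gives
$$\mathbb E\|Z_1+\dots+Z_m\|\le C\sqrt m\int_0^a\sqrt{1+\log\mathcal N(\varepsilon)}\,d\varepsilon.$$

Give a set $I\subset(0,2]$ the measure $\mathbb E(\|Z\|^2\cdot\#\{\text{discontinuities in }I\})$. The total mass is at most $\nu$. Partition $(0,2]$ into $O(1+\nu/\varepsilon^2)$ points and open intervals, each open interval having mass at most $\varepsilon^2/4$.

On each piece $I$, the variable $\sup_IZ-\inf_IZ$ has $L^2$ norm at most $\varepsilon$. So $\mathcal N(\varepsilon)\le C(1+\nu/\varepsilon^2)$, and the bound follows.

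If $Z$ has finitely many values, convergence follows from the finite-dimensional central limit theorem and the boundedness of second moments. In general, replace $Z$ by $0$ outside a large finite symmetric set of values. By the bound just proved, the resulting error in the normalized expectation tends to zero as the set grows, uniformly in $m$. ∎

### 5.4. Proof of the limit in Theorem A

Take an infinite word of independent uniform letters $P,M$, and let $W_c$ be its prefix of length $c$. Then $d(W_c)\bmod6$ is the simple random walk on $\mathbb Z/6$.

Cut the word at the returns of this walk to $0$. This gives independent, identically distributed elements $\gamma_1,\gamma_2,\ldots\in\Gamma$. Their lengths in $P,M$ have mean $6$ and exponential tails, so $|\gamma_i|_\Gamma$ also has exponential tails. Exchanging the letters shows that their law is invariant under conjugation by $J$. Put $G_n=\gamma_1\cdots\gamma_n$.

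*Step 1: dyadic decomposition.* Let $B_{j,i}$ be the product of the $i$-th consecutive block of $2^j$ factors. Put
$$\delta_{0,i}=f_{\gamma_i},\qquad \delta_{j,i}=f_{B_{j,i}}-f_{B_{j-1,2i-1}}-f_{B_{j-1,2i}}\quad(j\ge1).$$
Splitting $G_n$ according to the binary expansion of $n$ and using (7), we get
$$f_{G_n}=\sum_{j\ge0}\ \sum_{i\le n/2^j}\delta_{j,i}+O(\log 2n). \tag{10}$$

For fixed $j$, the $\delta_{j,i}$ are independent, identically distributed and symmetric. For $j\ge1$, they have norm at most $9$ and at most $C2^j$ discontinuities in expectation. For $j=0$, the moments required in Lemma 5.1 are finite. That lemma and Lévy's maximal inequality for symmetric sums give
$$\mathbb E\max_{k\le n}\Bigl\|\sum_{i\le k/2^j}\delta_{j,i}\Bigr\|\le C\sqrt{n\,(j+1)\,2^{-j}}. \tag{11}$$
These bounds are summable in $j$, so
$$\mathbb E\max_{k\le n}\|f_{G_k}\|\le C\sqrt n. \tag{12}$$

Now fix $k$. The terms of (10) with $j\le k$ add up to $\lfloor n/2^k\rfloor$ independent copies of $f_{G_{2^k}}$, plus a remainder of expected norm $O_k(1)$. By Lemma 5.1, the expected norm of their sum, divided by $\sqrt n$, converges.

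By (11), the terms with $j>k$ contribute at most $\varepsilon_k\sqrt n$ in expectation, where $\varepsilon_k\to0$. Hence the limit
$$\kappa_0=\lim_{n\to\infty}\mathbb E\|f_{G_n}\|/\sqrt n$$
exists and is finite.

*Step 2: words of fixed length.* For large $c$, put $n=\lfloor c/6-c^{4/5}\rfloor$. By Chebyshev's inequality, the number of complete factors $\gamma_i$ in $W_c$ lies in $[n,n+3c^{4/5}]$ outside an event of probability $O(c^{-3/5})$. The final incomplete factor has bounded expected length.

Outside the exceptional event, apply (7), (8) and (12), the last to the factors after $\gamma_n$. On the exceptional event, use $\|F_{W_c}\|\le Cc$ and $\|f_{G_n}\|\le C\tau_n$. Here $\tau_n$ is the $n$-th return time, whose mean and variance are $O(c)$. Together these give
$$\mathbb E\|F_{W_c}-f_{G_n}\|=O(c^{2/5}).$$

Conditioning on the first letter being $P$ at most doubles this error. By symmetry it does not change the law of $\|f_{G_n}\|$. So the average of $\|F_W\|$ over the words of length $c$ beginning with $P$ is
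$$\bigl(\kappa_0/\sqrt6+o(1)\bigr)\sqrt c. \tag{13}$$

*Step 3: words in $\mathcal W_c$.* Put $k=\lfloor c^{1/4}\rfloor$. Each word of length $c-k$ beginning with $P$ has $2^{k-1}/3+O(1)$ extensions to a word of $\mathcal W_c$. The prefix of length $c-k$ of a uniform element of $\mathcal W_c$ therefore has density $1+O(2^{-k})$ with respect to the uniform distribution on such words.

By (8), deleting the last $k$ letters changes $F_W$ by $O(k)$. Thus (13) is also the average of $\|F_W\|$ over $\mathcal W_c$.

By (9) and §5.1,
$$\lim_{c\to\infty}\frac{\bar g(c)}{\sqrt c}=\frac{\kappa_0}{2\sqrt6}<\infty.$$
This limit is at least $1/\sqrt{2\pi}$ by (2). Theorem A is proved. ∎

## References

- [BBL] S. Baader, I. Banfield, L. Lewark, *Untwisting 3-strand torus knots*, Bull. London Math. Soc. 52 (2020), 429–436.
- [BFLL] S. Baader, P. Feller, L. Lewark, L. Liechti, *On the topological 4-genus of torus knots*, Trans. Amer. Math. Soc. 370 (2018), 2639–2656.
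- [BKLMR] S. Baader, A. Kjuchukova, L. Lewark, F. Misev, A. Ray, *Average four-genus of two-bridge knots*, arXiv:1902.05721.
- [BF] M. Borodzik, S. Friedl, *The unknotting number and classical invariants I*, Algebr. Geom. Topol. 15 (2015); arXiv:1203.3225.
- [BZ] G. Burde, H. Zieschang, *Knots*, de Gruyter, 2003.
- [CLMR] M. Cohen, A. Lowrance, N. Madras, S. Raanes, *Average signature and 4-genus of 2-bridge knots*, arXiv:2406.17738.
- [FL] P. Feller, L. Lewark, *Balanced algebraic unknotting, linking forms, and surfaces in three- and four-space*, J. Differential Geom. (2024); arXiv:1905.08305.
- [GG] J.-M. Gambaudo, É. Ghys, *Braids and signatures*, Bull. Soc. Math. France 133 (2005).
- [KP] P.-V. Koseleff, D. Pecker, *Chebyshev diagrams for two-bridge knots*, arXiv:0909.3281.
- [Lam] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, Amer. Math. Soc., 2005.
- [Le] D. Leep, *The u-invariant of p-adic function fields*, J. reine angew. Math. 679 (2013).
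- [Li] R. Litherland, *Signatures of iterated torus knots*, Lecture Notes in Math. 722, Springer, 1979.
- [Mc] D. McCoy, *Null-homologous twisting and the algebraic genus*, 2019–20 MATRIX Annals, Springer, 2021.
- [PS] R. Parimala, V. Suresh, *The u-invariant of the function fields of p-adic curves*, Ann. of Math. 172 (2010).
- [Po] M. Powell, *The four-genus of a link, Levine–Tristram signatures and satellites*, J. Knot Theory Ramifications 26 (2017).
- [Sa] P. Salberger, *Zero-cycles on rational surfaces over number fields*, Invent. Math. 91 (1988).
- [Su] V. Suresh, *Third Galois cohomology group of function fields of curves over number fields*, Algebra Number Theory 14 (2020).
- [Sw] R. Swan, *Projective modules over Laurent polynomial rings*, Trans. Amer. Math. Soc. 237 (1978).
- [VW] A. van der Vaart, J. Wellner, *Weak Convergence and Empirical Processes*, Springer, 1996.
- [Wi] E. Witt, *Theorie der quadratischen Formen in beliebigen Körpern*, J. reine angew. Math. 176 (1937).
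- [Ya] K. Yanagida, *Blanchfield pairings from the Burau representation and the topological slice genus of positive 3-braid knots*, arXiv:2612.02280.
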